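\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\title[Free boundary minimal surfaces of every type]{Free boundary minimal surfaces of every topological type in convex three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a compact three-manifold with nonnegative Ricci curvature and strictly convex boundary contains properly embedded free boundary minimal surfaces of every genus and with every number of boundary components. This applies in particular to all smooth, strictly convex bodies in $\R^3$.
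\end{abstract}

\maketitle

\section{Introduction}

\subsection{Definitions and results}
Let $(M,g)$ be a compact, connected Riemannian three-manifold with non-empty smooth boundary. We call $\partial M$ \emph{strictly convex} when its second fundamental form is positive definite. A compact surface $\Gamma\subseteq M$ is \emph{properly embedded} when it meets $\partial M$ transversally and exactly along $\partial\Gamma$. It is \emph{free boundary minimal} when, in addition, its mean curvature vanishes and it meets $\partial M$ orthogonally. It has \emph{type} $(\gamma,b)$ when it is connected and orientable, with genus $\gamma$ and $b$ boundary components.

Gr\"uter and Jost \cite{GJ} found an embedded free boundary minimal disk in every strictly convex body of $\R^3$, and M\'aximo, Nunes and Smith \cite{MNS} found an annulus. The degree constructed in \cite{MNS} vanishes for all other types. In the round ball every type occurs, by work of Karpukhin, Kusner, McGrath and Stern \cite{KKMS} which relies on the symmetries of the ball. We show that no symmetry is needed:

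\begin{theorem}\label{baby}
Every compact domain of $\R^3$ with smooth, strictly convex boundary contains a properly embedded free boundary minimal surface of type $(\gamma,b)$, for every $\gamma\geq0$ and every $b\geq1$.
\end{theorem}

The main theorem of \cite{MNS} gives an annulus whenever $\Ric\geq0$ and $\partial M$ is a level set of a strictly convex function. Ach\'e, Maximo and Wu \cite{AMW} weakened the second hypothesis to strict convexity of $\partial M$. In that setting, Sarnataro, Stryker, Wang and Zhou \cite{SSWZ} obtained three disks, following work of Haslhofer and Ketover \cite{HK}, and Ko and Shao \cite{KS} recently obtained three annuli. To our knowledge, no other type was known to occur in all such manifolds. The closed counterpart of the problem was solved by Chu \cite{Chu}, who used the theory of Chu, Li and Wang \cite{CLW} to find minimal surfaces of every genus in three-spheres of positive Ricci curvature. Our general result, which contains Theorem \ref{baby}, is the following:

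\begin{theorem}\label{main}
Let $(M,g)$ be a compact three-manifold with nonnegative Ricci curvature and strictly convex boundary. For every $\gamma\geq0$ and every $b\geq1$, $M$ contains a properly embedded free boundary minimal surface of type $(\gamma,b)$. If $2\gamma+b\geq3$, this surface may be chosen with Morse index at most $2b$ when $\gamma=0$, and at most $2\gamma+2b+1$ when $\gamma\geq1$.
\end{theorem}

\begin{remark}
Such a manifold is diffeomorphic to a ball, so the theorem covers every connected surface with boundary that can be properly embedded in it. For disks and annuli we quote the results above. The cases $2\gamma+b\geq3$ are proved here.
\end{remark}

\begin{remark}
Ko and Shao \cite[\S1.2.2]{KS} conjectured that every type with $b\geq2$ occurs, with index at most $2\gamma+b+2$. Theorem \ref{main} proves the existence part of this conjecture, and also treats $b=1$. Our index bound equals $2\gamma+b+2$ when $b=1$ and $\gamma\geq1$. It is larger in the range they consider, and we do not know whether their bound holds there.
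\end{remark}

\subsection{Idea of the proof}
We replace the degree by a min-max argument in which surfaces may be crushed by ambient maps. Call a surface \emph{collapsed} when a topologically essential part of it has been crushed to a point. We construct a family, over the product of a simplex and a three-ball, which cannot be deformed so that all of its members are collapsed. The obstruction is a colouring of the curves and arcs of the surface, to which a Sperner-type argument applies.

We then minimise the largest area of a member which is not collapsed. By the multiplicity one theorem of \cite{SSWZ}, the resulting width is the area of a free boundary minimal surface $\Gamma$. If $\Gamma$ had the wrong type, every member near $\Gamma$ would contain a small essential curve or arc. Collapsing these would lower the width, which is absurd.

The scheme of pinching surfaces near a minimal surface of lower complexity is due to Chu, Li and Wang \cite{CL,CLW,Chu}, and was adapted to annuli in \cite{KS}. Our obstruction differs from the linking argument of \cite{Chu}. It is suggested by Bachman's topological index \cite{Ba} and by Broaddus's spheres in the curve complex \cite{Br}. The three-ball of parameters plays the role of the conformal dilations of Marques and Neves \cite{MN1}.

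\subsection{Overview of the paper}

\subsubsection{Section 2} We define the surfaces and deformations to be used, and state the compactness and min-max theorems on which we rely.

\subsubsection{Section 3} We construct the family and prove that it cannot be entirely collapsed. No metric is involved.

\subsubsection{Section 4} We study surfaces close to a given free boundary minimal surface.

\subsubsection{Section 5} We determine the type and bound the index of the surface which realises the width, and we prove Theorem \ref{main}.

\section{The Global Theory}

\subsection{Convex metrics}
Call a metric on $M$ \emph{convex} when $\Ric\geq0$ and $\partial M$ is strictly convex. By Fraser and Li \cite{FL}, $M$ is then diffeomorphic to the closed unit ball $B\subseteq\R^3$, it contains no closed minimal surface, and any two properly embedded free boundary minimal surfaces intersect. We identify $M$ with $B$. Each such surface $\Gamma$ is connected and two-sided, and cuts $M$ into two components. It is unstable, because its index form
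\[
Q(w)=\int_\Gamma|\nabla w|^2-\big(\Ric(N,N)+|A|^2\big)w^2-\int_{\partial\Gamma}II(N,N)\,w^2
\]
is negative on $w=1$. We use the compactness theorem of \cite{FL} in the form recorded in \cite[\S2.1]{MNS}:

\begin{theorem}[Fraser--Li]\label{FL}
Let $g_j\to g$ smoothly, all these metrics being convex. If $\Gamma_j$ is a properly embedded free boundary minimal surface of a fixed type for $g_j$, then a subsequence converges smoothly, with multiplicity one, to such a surface of the same type for $g$.
\end{theorem}

From now on $2\gamma+b\geq3$, and $\Sigma\subseteq M$ is a fixed properly embedded surface of type $(\gamma,b)$, which will be specified in Section \ref{model}. Thus $\chi(\Sigma)<0$. Let $\Omega_0$ be one side of $\Sigma$. Let $\cM(g)$ be the set of properly embedded free boundary minimal surfaces whose first Betti number is at most that of $\Sigma$. Call a convex metric \emph{good} when $\Ric>0$ and the elements of $\cM(g)$ are non-degenerate and have distinct areas.

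If $\Ric>0$ and the elements of $\cM(g)$ are non-degenerate, then $\cM(g)$ is finite by Theorem \ref{FL}. By the same theorem and the implicit function theorem, for $g'$ near $g$ the set $\cM(g')$ consists of exactly one surface near each element of $\cM(g)$. This surface is non-degenerate and depends smoothly on $g'$.

\begin{lemma}\label{good}
Every convex metric is a smooth limit of good metrics.
\end{lemma}

\begin{proof}
Let $h$ be a function on $M$ without critical points, and put $f=e^{ah}$. For large $a$, the tensor $\Hess f+(\Delta f)g$ is positive definite. It is the derivative at $s=0$ of the Ricci tensor of $e^{-2sf}g$, so we may assume that $\Ric>0$. By the bumpy metrics theorem \cite{ACS}, we may also assume that all elements of $\cM(g)$ are non-degenerate. Choose a function $f'$ whose integrals over these finitely many surfaces are distinct. These integrals are the derivatives at $t=0$ of the areas of the corresponding elements of $\cM(e^{tf'}g)$. Hence $e^{tf'}g$ is good for small $t\neq0$.
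\end{proof}

\subsection{Generalised surfaces}
A \emph{pinching} is a smooth map $\psi:M\to M$ which is a $C^\infty$ limit of diffeomorphisms and which, for some finite set $P$, restricts to a diffeomorphism from $M\setminus\psi^{-1}(P)$ onto $M\setminus P$. It maps $\partial M$ to itself with degree $\pm1$. A \emph{family} of pinchings is required to be $C^\infty$-continuous, with sets $P$ of bounded cardinality. Compositions of families are families.

The basic example is given, in a chart modelled on $\R^3$ or on a closed half-space, by
\[
\kappa^t(\xi)=\big(1-t+t\,\theta(|\xi|)\big)\xi,\qquad 0\leq t\leq1.
\]
Here $\theta$ is smooth and non-decreasing, vanishes exactly on $[0,R]$, and equals $1$ on $[R',\infty)$. We call this a \emph{radial pinching} with \emph{core} $\{|\xi|\leq R\}$ and \emph{support} $\{|\xi|\leq R'\}$. It is a diffeomorphism for $t<1$, and $\kappa^1$ maps the core to a point.

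A \emph{generalised surface} is the restriction $u=\psi|_\Sigma$ of a pinching. We write $V(u)$ for its varifold, $|u|$ for its area, and $\Omega(u)=\psi(\Omega_0)$. The perimeter of $\Omega(u)$ in the interior of $M$ is $|u|$. In a family, $V(u)$ varies continuously, and $\Omega(u)$ varies continuously in $L^1$.

A compact connected subset of $\Sigma$ is \emph{essential} when it lies in no open subset homeomorphic to a plane or to a closed half-plane. Hausdorff limits of essential sets are essential. \emph{Curves} are simple and closed, and \emph{arcs} are simple and properly embedded. A curve is essential when it is not contractible, so the boundary components are essential. An arc is essential when it is not parallel to the boundary. We call $u$ \emph{collapsed} when it is constant on some essential set, and \emph{intact} otherwise. If $u$ is collapsed, so is $\psi\circ u$ for every pinching $\psi$.

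\begin{lemma}\label{collapse}
Let $\Phi$ be a family of generalised surfaces over a compact polyhedron $Z$ of dimension $L-1$. Let $A\subseteq U\subseteq Z$, with $A$ compact and $U$ open. Let $\rho$ be small, and suppose that for each $x\in A$, $\Phi(x)$ maps some essential curve or arc to a set of diameter less than $\rho$. Then there is a family of pinchings $\psi_x$, equal to the identity for $x\notin U$, such that:
\begin{enumerate}
\item $\psi_x\circ\Phi(x)$ is collapsed for all $x\in A$; and
\item each $\psi_x$ is $C$-Lipschitz, and is the identity outside $L$ balls of radius $C\rho$.
\end{enumerate}
The constant $C$ and the required smallness of $\rho$ depend only on $(M,g)$ and $L$.
\end{lemma}

\begin{proof}
There is $C_1\geq1$ such that, for all $p\in M$ and all small $r$, some $C_1$-Lipschitz radial pinching has core containing $B_r(p)$ and support contained in $B_{C_1r}(p)$. It is centred at $p$ or at a nearby point of $\partial M$.

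Take the barycentric subdivision of a fine triangulation of $Z$. Its vertices fall into $L$ classes, and the open stars of the vertices in any one class are disjoint. Consider the vertices $a$ whose open star meets $A$. We may assume that each such star lies in $U$, and that on it $\Phi$ maps one fixed essential curve or arc $c_a$ into one fixed ball $B_{2\rho}(p_a)$.

Put $\rho_k=(10C_1)^k\rho$. For $a$ in the $k$-th class, let $\kappa_a^t$ be the radial pinching associated with $B_{\rho_k}(p_a)$. Let $t_a$ be the minimum of $1$ and $L$ times the barycentric coordinate of $a$. Define $\psi_x$ by applying the maps $\kappa_a^{t_a(x)}$ in increasing order of class. At most $L$ of them differ from the identity, which gives (2).

If $x\in A$, then $t_a(x)=1$ for some $a$, say of class $k$. The earlier maps move points by at most $2C_1\sum_{i<k}\rho_i<\rho_k/2$. The image of $c_a$ therefore lies in the core of $\kappa_a^1$ when this map is applied, which gives (1).
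\end{proof}

\subsection{The min-max theorem}
The deepest result that we use is the multiplicity one theorem of \cite{SSWZ}. It extends that of Wang and Zhou \cite{WZ} to the free boundary setting, and includes the topological bound of Franz and Schulz \cite{FS}.

\begin{theorem}[Sarnataro--Stryker--Wang--Zhou]\label{minmax}
Let $g$ be convex, and let $\Phi$ be a family of generalised surfaces over a finite cubical complex $X$. Let
\[
\mathbf L=\inf_f\max_{x\in X}|f_x\circ\Phi(x)|,
\]
where $f$ ranges over the continuous families of diffeomorphisms of $M$ which are homotopic to the constant family $\mathrm{Id}$. If $\mathbf L>0$, then $\mathbf L$ is the area of an element of $\cM(g)$.
\end{theorem}

In \cite[Theorems 1.3 and 3.4]{SSWZ}, $\mathbf L$ is expressed as the total area of disjoint minimal surfaces with multiplicities, the unstable two-sided ones having multiplicity one. For convex metrics this reduces to the statement above. The families in \cite{SSWZ} consist of smooth surfaces, whereas ours have a bounded number of singular points. The theory for such families is set up in \cite[\S2]{CL} for closed manifolds and in \cite[\S2.3]{KS} for free boundaries, and \cite{KS} applies the multiplicity one theorem to them. We recall why the singular points make no difference.

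The proof in \cite{SSWZ} performs min-max for the functionals $|u|-\int_{\Omega(u)}h$, with $h$ vanishing near $\partial M$, and then lets $h$ tend to $0$. The family enters only in the tightening and in the combinatorial argument. These steps compose it with ambient isotopies, and need only the continuity of $V$ and $\Omega$. They produce members $u_j=\psi_j|_\Sigma$ which converge to a stationary pair and are almost minimising in at least one annulus of every admissible collection. The stability of the limit in such annuli is tested with ambient flows, and so follows as in the smooth case.

Smoothness of the $u_j$ is needed for the regularity theorem and the topological bound, whose hypothesis is the almost minimising property in small annuli. After passing to a subsequence, the singular sets $P_j$ converge to a finite set $P$. Approximate $\psi_j$ by a diffeomorphism, and correct it by a diffeomorphism close to the identity so that it agrees with $\psi_j$ over the complement of the $1/j$-neighbourhood of $P_j$. This gives smooth embeddings of $\Sigma$ with the same limit. They eventually coincide with the $u_j$ in any annulus whose closure misses $P$. Since this includes all sufficiently small annuli about any point, they satisfy the required hypothesis.

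\section{The Topological Theory}

\subsection{The model surface}\label{model}
Identify a neighbourhood of the equatorial disk $D$ of $M$ with $D\times(-1,1)$. Remove from $D$ small disjoint open disks $H_1,\dots,H_\gamma$ in its interior, and $b$ small half-disks along its boundary. Write the remaining region as $D'=\{f\geq0\}$, where $f<1$ has $0$ as a regular value. We set
\[
\Sigma=\{z^2=f\},\qquad\Omega_0=\{z^2<f\}.
\]
Thus $\Sigma$ consists of two sheets over $D'$, and has type $(\gamma,b)$. The preimage in $\Sigma$ of an arc of $D'$ will be called its \emph{double}.

Let $\beta_1,\dots,\beta_b$ be the boundary components of $\Sigma$, in cyclic order. Let $\alpha_j$ be the arc of $\Sigma$ which joins $\beta_j$ to $\beta_{j+1}$ along a removed half-disk, where $\beta_{b+1}=\beta_1$. If $\gamma\geq1$, choose disjoint arcs $\ell_1,\dots,\ell_\gamma$ in $D'$, with $\ell_1$ joining $\alpha_b$ to $\partial H_1$, and $\ell_i$ joining $\partial H_{i-1}$ to $\partial H_i$ for $i\geq2$. Let $c_{2i}$ be the double of $\ell_i$, and let $c_{2i+1}=\partial H_i$ for $1\leq i<\gamma$. Define
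\[
\cE=\begin{cases}
\{\beta_1,\alpha_1,\dots,\beta_{b-1},\alpha_{b-1}\}&\text{if }\gamma=0,\\
\{\beta_1,\alpha_1,\dots,\beta_b,\alpha_b,c_2,\dots,c_{2\gamma}\}&\text{if }\gamma\geq1.
\end{cases}
\]
All elements of $\cE$ are essential. Their number $n$ is $2b-2$ in the first case and $2\gamma+2b-1$ in the second.

\begin{lemma}\label{nonfilling}
For each $e\in\cE$, some essential curve or arc misses all the other elements of $\cE$.
\end{lemma}

\begin{proof}
Suppose that $\gamma\geq1$. If $e$ is $\beta_j$, $\alpha_j$ or $c_{2i+1}$, take the double of an arc of $D'$ which joins the projection of $e$ to $\partial H_\gamma$ and misses the projections of the other elements. This double crosses $\partial H_\gamma$ once. If $e=c_{2i}$, take a loop in the upper sheet around $H_i\cup\ell_{i+1}\cup\dots\cup\ell_\gamma\cup H_\gamma$. It crosses $c_{2i}$ once.

Suppose that $\gamma=0$. If $e=\alpha_j$, take the double of an arc from $\alpha_j$ to $\alpha_b$. If $e=\beta_j$, take an arc in the upper sheet from $\beta_j$ to $\beta_b$.
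\end{proof}

\subsection{The initial family}
Let $\Delta=\{s\in[0,1]^{\cE}:\sum s_e=1\}$, and let
\[
Z=\Delta\times B.
\]
Observe that $\dim Z=n+2$ is the index bound of Theorem \ref{main}.

\begin{proposition}\label{initial}
There is a family $\Phi_0$ of generalised surfaces over $Z$ such that:
\begin{enumerate}
\item if $s_e=0$, then $\Phi_0(s,v)$ is constant on $e$; and
\item if $|v|=1$, then $\Phi_0(s,v)$ maps some essential curve or arc to the point $v\in\partial M$.
\end{enumerate}
\end{proposition}

\begin{proof}
Each $e\in\cE$ spans a disk $D_e$ with $D_e\cap\Sigma=e$. For $\beta_j$ this is a component of $\overline{\Omega}_0\cap\partial M$. For $\alpha_j$ and $c_{2i+1}$ it is the removed half-disk or disk, and for $c_{2i}$ it is the vertical disk over $\ell_i$. For a non-empty proper subset $I\subset\cE$, let $D_I$ be the union of the $D_e$ with $e\in I$. If $I$ contains all of $\beta_1,\alpha_1,\dots,\beta_b,\alpha_b$, we add to $D_I$ the closed upper hemisphere of $\partial M$. Then $D_I$ increases with $I$, and meets $\Sigma$ exactly in the elements of $I$.

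Each component of $D_I$ is a tree of disks joined at points, or a hemisphere with such disks attached along arcs or half-disks. It is therefore collapsible, and its intersection with $\partial M$ is collapsible or empty. Its regular neighbourhoods are consequently balls or half-balls. Using Lemma \ref{nonfilling}, and proceeding in decreasing order of $|I|$, choose regular neighbourhoods $B_I\subset B_I'$ of $D_I$ such that:
\begin{itemize}
\item there are disjointly supported radial pinchings whose cores are the components of $B_I$ and whose supports are those of $B_I'$;
\item $B_I'\subseteq B_J$ whenever $I\subsetneq J$; and
\item $B_I'$ misses two disjoint essential curves or arcs.
\end{itemize}
Let $\kappa_I^t$ be the composition of these radial pinchings, and put
\[
t_I(s)=\min\Big\{1,\ n^2\big(\min_{e\notin I}s_e-\max_{e\in I}s_e\big)_+\Big\}.
\]
For given $s$, the sets $I$ with $t_I(s)>0$ are nested. Let $C_s$ be the composition of the maps $\kappa_I^{t_I(s)}$, smaller sets being applied first.

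If $s_e=0$, then two consecutive coordinates of $s$, arranged in increasing order, differ by at least $1/n^2$. Thus $t_I(s)=1$ for some $I$, and this $I$ contains $e$. The earlier maps preserve each component of $B_I$, so $C_s$ is constant on $e$.

For every $s$, the map $C_s$ is the identity outside some $B_I'$. There is therefore $\rho_0>0$ such that, for all $s\in\Delta$ and $q\in\partial M$, $C_s$ fixes pointwise an essential curve or arc which misses the Euclidean ball of radius $\rho_0$ about $q$.

For $v\in\partial B$, a M\"obius transformation identifies $M\setminus\{-v\}$ with a closed half-space, sending $v$ to $0$. Once normalised, it is unique up to rotation. In this chart take a fixed radial pinching $\kappa_v^t$ whose core contains the complement of the ball of radius $\rho_0$ about $-v$. Then $R_{tv}=\kappa_v^t$ defines a family of pinchings over $B$, and $\Phi_0(s,v)=R_v\circ C_s|_\Sigma$ has both properties.
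\end{proof}

Let $\cA$ be the set of families $\Phi(x)=\psi_x\circ\Phi_0(x)$, where $\psi$ is a family of pinchings over $Z$. Our aim in this section is to prove:

\begin{theorem}\label{topological}
Every family in $\cA$ has an intact member.
\end{theorem}

\subsection{Colouring curves and arcs}
We begin with a closed orientable surface $S$ of genus $\gamma\geq1$. Let $c_1,\dots,c_{2\gamma}$ be a basis of $H_1(S;\mathbb Z_2)$ with $c_k\cdot c_l=1$ exactly when $|k-l|=1$. Let $F_k$ be the span of $c_1,\dots,c_k$. We assign to each essential curve $c$ a \emph{level} in $\{1,\dots,2\gamma\}$, as follows.
\begin{itemize}
\item If $c$ is non-separating, its level is the least $k$ with $c\cdot c_k\neq0$.
\item If $c$ is separating, it splits the homology into two non-zero orthogonal summands. Its level is the least $k$ such that $F_k$ lies in neither summand.
\end{itemize}
A curve of level $k$ meets every curve in the class $c_k$. This is clear in the first case. In the second, $c_k$ would otherwise lie in one summand. For $k\geq2$ this would be the summand containing $F_{k-1}$, since $c_k\cdot c_{k-1}=1$. For any $k$, $F_k$ would then lie in a summand.

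\begin{lemma}\label{closed}
There are no pairwise disjoint essential curves $\epsilon_1,\dots,\epsilon_{2\gamma}$ in $S$ with $\epsilon_k$ of level $k$.
\end{lemma}

\begin{proof}
Suppose that there are. Summands have dimension at most $2\gamma-2$, so $\epsilon_{2\gamma}$ is non-separating, and its class $r$ spans $F_{2\gamma-1}^\perp$. If $\gamma=1$, then $r=c_1$, and $\epsilon_1$ meets $\epsilon_2$, which is absurd.

Let $\gamma\geq2$. If $\epsilon_{2\gamma-1}$ were non-separating, its class would lie in the symplectic plane $F_{2\gamma-2}^\perp$ and be orthogonal to $r$. It would then equal $r$, and have level $2\gamma$. Hence $\epsilon_{2\gamma-1}$ is separating, with summands $F_{2\gamma-2}$ and $F_{2\gamma-2}^\perp$. Every essential curve on the side of genus one corresponding to $F_{2\gamma-2}^\perp$ has level at least $2\gamma-1$. The curves $\epsilon_1,\dots,\epsilon_{2\gamma-2}$ therefore lie on the other side, and are not parallel to its boundary. Cap that side with a disk. They remain essential, and have the same levels with respect to $c_1,\dots,c_{2\gamma-2}$. The result follows by induction.
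\end{proof}

Give $\Sigma$ a hyperbolic metric with geodesic boundary, in which the $\alpha_j$ are geodesics orthogonal to the boundary. Each essential curve or arc is isotopic to a unique \emph{geodesic}, by which we mean a simple closed geodesic, possibly some $\beta_j$, or a simple geodesic arc orthogonal to the boundary. If two classes have disjoint representatives, their geodesics are disjoint or equal.

When $\gamma\geq1$, let $S$ be obtained by capping the boundary components of $\Sigma$ with disks. Join $\alpha_1,\dots,\alpha_b$ across the caps to form a curve $c_1$. Then $c_1,\dots,c_{2\gamma}$ is a basis as above.

The \emph{colour} of a geodesic $c$, and of its isotopy class, is the element of $\cE$ given by the first of the following rules which applies.
\begin{enumerate}
\item If $c$ is an arc with an end on some $\beta_j\in\cE$, its colour is the first such $\beta_j$.
\item If $c$ meets one of $\alpha_1,\dots,\alpha_{b-1}$, its colour is the first such $\alpha_j$.
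\item If $c$ is contractible in $S$, or has level $1$, its colour is $\alpha_b$. If it has level $k\geq2$, its colour is $c_k$.
\end{enumerate}
When $\gamma=0$, one of the first two rules always applies, since the complement of the elements of $\cE$ is a half-plane. When $\gamma\geq1$, the third rule concerns only closed curves.

\begin{proposition}\label{colour}
\leavevmode
\begin{enumerate}
\item A curve or arc of colour $e$ meets $e$.
\item No collection of pairwise disjoint geodesics contains all $n$ colours.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), only the case of the colour $\alpha_b$ in the third rule remains. If the geodesic $c$ missed $\alpha_b$, it would miss every $\alpha_j$, and hence $c_1$. It could then not have level $1$. Nor could it bound a disk in $S$. Such a disk would contain a cap, and hence all of $c_1$, which is not contractible.

For (2), suppose that we have disjoint geodesics, one of each colour. Let
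\[
T_j=\beta_1\cup\alpha_1\cup\dots\cup\alpha_{j-1}\cup\beta_j,
\]
and let $\tau_j$ be the geodesic isotopic to the frontier of a thin neighbourhood of $T_j$. In particular, $\tau_1=\beta_1$. Put $b'=b$ if $\gamma\geq1$, and $b'=b-1$ if $\gamma=0$. We show by descending induction that $\tau_j$ belongs to the collection for $j=b',\dots,1$.

If $\gamma=0$, the geodesic of colour $\alpha_{b-1}$ misses $T_{b-1}$. It thus lies in an annulus, and equals $\beta_b=\tau_{b-1}$. If $\gamma\geq1$, the geodesic of colour $\alpha_b$ cannot have level $1$, by Lemma \ref{closed}. It therefore bounds a disk in $S$. This disk contains a cap, and the geodesic can be isotoped off $T_b$, so it equals $\tau_b$.

Suppose that $\tau_{j+1}$ belongs to the collection, where $1\leq j<b'$. Let $\delta$ be the geodesic of colour $\alpha_j$. It meets $\alpha_j$, so it differs from $\tau_{j+1}$ and lies in the planar subsurface bounded by $\tau_{j+1},\beta_1,\dots,\beta_{j+1}$. By the first rule, it is closed. It misses $\alpha_1,\dots,\alpha_{j-1}$, so it lies in the pair of pants bounded by $\tau_j$, $\beta_{j+1}$ and $\tau_{j+1}$, and is one of these three curves. It is not $\beta_{j+1}$, on which the arc of colour $\beta_{j+1}$ ends. Hence $\delta=\tau_j$.

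The collection thus contains $\tau_1=\beta_1$. This meets the arc of colour $\beta_1$, which is absurd.
\end{proof}

\subsection{Proof of Theorem \ref{topological}}
We use the following observation.
\begin{itemize}
\item[$(*)$] If a compact connected subsurface $\Sigma'\subseteq\Sigma$ contains one essential set and misses another, then some component of its frontier is essential.
\end{itemize}
Indeed, otherwise each component of the frontier cuts off a disk or a half-disk. None of these contains $\Sigma'$, so they cover its complement, and the second set lies in one of them.

Suppose that every member of $\Phi=\psi\circ\Phi_0$ is collapsed. Let $K_x\neq\emptyset$ be the union of the essential sets on which $\Phi(x)$ is constant. Taking Hausdorff limits shows that $\{(x,q):q\in K_x\}$ is closed in $Z\times\Sigma$. Consequently,
\[
Z_0=\{x\in Z: K_x\text{ meets every essential curve and arc}\}
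\]
is closed.

\emph{Step 1: a map to $B$.} The set $\Phi(x)(K_x)$ is finite, since it consists of singular values of a pinching. For $x\in Z_0$ it is a single point $p(x)$. Otherwise we could apply $(*)$ to a component of a thin neighbourhood of $K_x$, and find an essential curve or arc missing $K_x$. Since $K_x$ meets $\partial\Sigma$, we have $p(x)\in\partial M$. The map $p$ is continuous on $Z_0$, by the closedness above.

By Proposition \ref{initial}(2), $p(x)=\psi_x(v)$ whenever $x=(s,v)\in Z_0$ and $|v|=1$. By Tietze's theorem, there is thus a continuous map $m:Z\to B$ which equals $p$ on $Z_0$ and equals $\psi_x(v)$ on $\Delta\times\partial B$. Since $Z$ is contractible, $m(s,\cdot)$ has degree $\pm1$ on $\partial B$.

\emph{Step 2: a map to $\partial\Delta$.} Let $x\notin Z_0$. Choose compact subsurfaces which are neighbourhoods of $K_x$ and shrink to it, each lying in the interior of the previous one. By $(*)$, all but finitely many have an essential frontier component. These components are pairwise disjoint, so they fall into finitely many isotopy classes. There is therefore an essential curve or arc $c_x$, disjoint from $K_x$, whose class has representatives in every neighbourhood of $K_x$.

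Choose $\epsilon(x)>0$ such that, for every $y$ within distance $\epsilon(x)$ of $x$, the set $K_y$ misses $c_x$, and $s_e(y)=0$ only if $s_e(x)=0$. Let $U_x\subseteq Z\setminus Z_0$ be the ball of radius $\epsilon(x)/2$ about $x$. Suppose that $U_x$ meets $U_y$, with $\epsilon(y)\leq\epsilon(x)$, say. Then $K_y$ misses $c_x$, so the classes of $c_x$ and $c_y$ have disjoint representatives.

Take a partition of unity $(\chi_x)$ on $Z\setminus Z_0$ subordinate to $(U_x)$. Define $\lambda:Z\setminus Z_0\to\Delta$ by letting $\lambda_e$ be the sum of those $\chi_x$ for which $c_x$ has colour $e$. By Proposition \ref{colour}(2), $\lambda$ takes values in $\partial\Delta$.

Moreover, $\lambda_e(y)=0$ whenever $s_e(y)=0$. Indeed, if $y\in U_x$, then $s_e(x)=0$, so $e\subseteq K_x$ by Proposition \ref{initial}(1). Thus $c_x$ misses $e$, and by Proposition \ref{colour}(1) it does not have colour $e$.

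\emph{Step 3: the degree.} Put $\chi=(1-2|m|)_+$, which vanishes near $Z_0$, and define $G:Z\to Z$ by
\[
G=\big(\chi\lambda+(1-\chi)s,\ m\big).
\]
This map preserves $\Delta\times\partial B$ and each face $\{s_e=0\}\times B$. Linear interpolation in the first factor is thus a homotopy of maps of the pair $(Z,\partial Z)$ from $G$ to $(s,m)$. By Step 1, the latter has degree $\pm1$, so $G$ is surjective. However, when $m=0$ the first component of $G$ is $\lambda\in\partial\Delta$. Hence $G$ omits every point of $\mathrm{Int}(\Delta)\times\{0\}$. This contradiction proves the theorem.\qed

\section{The Local Theory}

In this section $g$ is convex, $\Gamma$ is a properly embedded free boundary minimal surface of area $|\Gamma|$, and $\Omega_\Gamma$ is one of its sides. We put
\[
d(u)=\min\big\{\Vol(\Omega(u)\sd\Omega_\Gamma),\ \Vol(\Omega(u)\sd(M\setminus\Omega_\Gamma))\big\}.
\]
We say that $u$ is \emph{$r$-close} to $\Gamma$ when $|u|\leq|\Gamma|+r$ and $d(u)\leq r$. By Reshetnyak's continuity theorem, if $u_j$ is $r_j$-close to $\Gamma$ and $r_j\to0$, then $V(u_j)$ converges to the varifold of $\Gamma$.

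Since $\Gamma$ is orthogonal to $\partial M$, there is a smooth vector field $Y$, tangent to $\partial M$, which is the outward unit normal of $\Omega_\Gamma$ along $\Gamma$ and satisfies $|Y|<1$ elsewhere. By the divergence theorem, every set $E$ of finite perimeter satisfies
\begin{equation}\label{calibration}
|\Gamma|\leq\Per(E)+C_0\Vol(E\sd\Omega_\Gamma),\qquad C_0=1+\max|\dv Y|.
\end{equation}

\subsection{Small curves and arcs}

\begin{proposition}\label{small}
For every $\rho>0$ there is $r>0$ such that, in each of the following cases, $u$ maps some essential curve or arc to a set of diameter less than $\rho$:
\begin{enumerate}
\item $|u|\leq r$;
\item $u$ is $r$-close to $\Gamma$, and $\Gamma$ does not have type $(\gamma,b)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $(u_j)$ is a sequence of counterexamples with $r\to0$. After halving $\rho$, we may assume that the $u_j$ are smooth embeddings. Let $h_j$ be the hyperbolic metric with geodesic boundary which is conformal to $u_j^*g$.

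If the double of $(\Sigma,h_j)$ had arbitrarily short closed geodesics, the collar lemma would give families of essential curves or arcs in $\Sigma$ with extremal length tending to $0$. As the areas are bounded, some of these would have arbitrarily short images, which is excluded. By Mumford's compactness theorem we may therefore assume, after reparametrising, that $h_j\to h$ smoothly. The energy of $u_j$ is its area, so we may also assume that $u_j$ converges weakly in $W^{1,2}$ to a map $u$. The trace of $u$ on $\partial\Sigma$ takes values in $\partial M$.

The map $u$ is not constant. Otherwise, apply Fubini's theorem in an annulus foliated by essential curves. Along one of these curves, a subsequence of $(u_j)$ is bounded in $W^{1,2}$ and converges to a constant in $L^2$. It then converges uniformly, which is excluded. This settles case (1), in which the energies tend to $0$.

In case (2), let $\omega$ be the contraction of the volume form with $Y$. By the divergence theorem, after passing to a subsequence and orienting $\Sigma$ suitably, $\int_\Sigma u_j^*\omega\to|\Gamma|$. Hence
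\[
\int_\Sigma\Big(\tfrac12|du_j|^2\,dA_{h_j}-u_j^*\omega\Big)\longrightarrow0.
\]
The integrand is a nonnegative quadratic form in $du_j$, with coefficients depending continuously on $u_j$ and $h_j$. By lower semicontinuity, $\frac12|du|^2dA_h=u^*\omega$ almost everywhere.

Since $|Y|<1$ off $\Gamma$, $du$ vanishes almost everywhere on $\{u\notin\Gamma\}$. The $W^{1,2}$ function $\mathrm{dist}(u,\Gamma)$ is thus constant, and it vanishes because $u$ is not constant. So $u$ maps $\Sigma$ into $\Gamma$ and $\partial\Sigma$ into $\partial\Gamma$, and the equality above says that $u$ is weakly holomorphic.

By reflection, $u$ extends to a weakly holomorphic $W^{1,2}$ map between the doubles. Such a map is weakly harmonic, hence smooth \cite{He}. It is not constant, and $u$ has energy at most $|\Gamma|$, so it has degree one. It is therefore a biholomorphism, and restricts to a homeomorphism from $\Sigma$ onto $\Gamma$. This contradicts the hypothesis.
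\end{proof}

\subsection{Almost stationary surfaces}
Varifold convergence to $\Gamma$ does not imply that $d\to0$, since a thin doubled comb may cover half of $\Gamma$. We exclude this by measuring the first variation in the norm
\[
\|\delta V\|=\sup\big\{\delta V(X): X\text{ smooth and tangent to }\partial M,\ \|X\|_{C^1}\leq1\big\}.
\]
The argument is that of Allard's strong constancy lemma \cite{Al}.

\begin{proposition}\label{PS}
Let $\varphi\geq0$ be a continuous function which vanishes exactly on $\Gamma$. Put $V_j=V(u_j)$, and suppose that $|u_j|\to|\Gamma|$, $\int\varphi\,dV_j\to0$ and $\|\delta V_j\|\to0$. Then $d(u_j)\to0$.
\end{proposition}

\begin{proof}
We may assume that $V_j\to V$, and that $\Omega(u_j)\to\Omega$ in $L^1$. The varifold $V$ is supported in $\Gamma$, has mass $|\Gamma|$, and is stationary for fields tangent to $\partial M$. It gives no mass to $\partial\Gamma$, by the boundary monotonicity formula \cite{GJ2}. By the constancy theorem \cite[\S41]{Si}, it is the varifold of $\Gamma$. The characteristic function of $\Omega$ is constant on each side of $\Gamma$. It thus suffices to show that $\Omega$ is neither $\emptyset$ nor $M$.

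Suppose the contrary. Take Fermi coordinates $(y,z)$ near an interior point of $\Gamma=\{z=0\}$, with $y$ in a disk $U\subseteq\R^2$. After passing to a subsequence, there is a small $z_0>0$ such that the characteristic functions of $\Omega(u_j)$ converge in $L^1$ to the same constant on both of the disks $U\times\{\pm z_0\}$. Let $\theta_j(y)$ be the number of points of $u_j(\Sigma)$ in $\{y\}\times(-z_0,z_0)$. Then $\theta_j$ is even outside a set whose measure tends to $0$.

Let $a(y)\,dy$ be the area element of $\Gamma$, and put $f_j=(\theta_j-1)a$. By the area formula, $f_j\to0$ as distributions. Let $X=\zeta(z)\xi(y)$, where $\zeta$ is a fixed cut-off in $(-z_0,z_0)$ equal to $1$ near $0$, and $\xi\in C_c^\infty(U;\R^2)$ satisfies $|D\xi|\leq1$. The tangential divergence of $X$ is the sum of a term linear in $D\xi$ and a term linear in $\xi$, with continuous coefficients. On the tangent planes of $\Gamma$, the first term equals the Euclidean divergence of $\xi$. The integrals of the second converge uniformly in $\xi$, by the Arzel\`a--Ascoli theorem. The area formula therefore gives
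\[
\delta V_j(X)-\delta V(X)=\int_Uf_j\dv\xi\,dy+o(1),
\]
uniformly in $\xi$. The left-hand side tends to $0$ uniformly.

By the Hahn--Banach theorem, there are matrix-valued measures $\sigma_j$ on $U$, with total variation tending to $0$, such that $\int f_j\dv\xi=\int D\xi:d\sigma_j$ for all $\xi$. Taking $\xi$ to be a gradient gives $\Delta f_j=\dv\dv\sigma_j$. Let $T$ be the Calder\'on--Zygmund operator $\Delta^{-1}\dv\dv$ on $\R^2$. Then $f_j-T\sigma_j$ is harmonic in $U$ and tends to $0$ as a distribution, hence locally uniformly. In particular, $T\sigma_j$ is locally integrable in $U$. By the weak $(1,1)$ estimate, applied to mollifications of $\sigma_j$, it tends to $0$ locally in measure. Thus $\theta_j\to1$ locally in measure, which contradicts its parity.
\end{proof}

\subsection{The local minimax property}
The next result is a free boundary version of a theorem of White \cite{Wh}, in the form used by Marques and Neves \cite{MN2}; see also \cite{JZZ}. We prove it by the penalisation method of \cite{AFM}. Let $B^k$ be the closed unit ball of $\R^k$.

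\begin{proposition}\label{local}
Let $\Gamma$ be non-degenerate, of index $k$. There are $r_0,c>0$ and a smooth family $(F_w)_{w\in B^k}$ of diffeomorphisms of $M$, with $F_0=\mathrm{Id}$, with the following property. If $u$ is $r_0$-close to $\Gamma$, then the function $a_u(w)=|F_w\circ u|$ is strictly concave and satisfies
\[
\max_{\partial B^k}a_u\leq|\Gamma|-2c,\qquad\max_{B^k}a_u\geq|\Gamma|.
\]
\end{proposition}

\begin{proof}
Let $\phi_1,\dots,\phi_k$ be $L^2$-orthonormal eigenfunctions of $Q$ with negative eigenvalues, extended smoothly to $M$. Let $F_w$ be the time-one flow of $\varepsilon\sum w_i\phi_iY$. For small $\varepsilon$, the area of $F_w(\Gamma)$ has negative definite Hessian on $B^k$, and has its maximum at $0$. The functions $a_u$ converge to this function in $C^2$ as $V(u)$ converges to $\Gamma$. This proves everything except the last inequality.

Suppose that the last inequality fails for a sequence $(u_j)$ which is $r_j$-close to $\Gamma$, with $r_j\to0$. Passing to complements if necessary, we may assume that $\Omega(u_j)\to\Omega_\Gamma$. Define $\Pi(E)\in\R^k$ by
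\[
\Pi_i(E)=\int_E\phi_i-\int_{\Omega_\Gamma}\phi_i.
\]
The map $w\mapsto\Pi(F_w(\Omega_\Gamma))$ has derivative $\varepsilon\,\mathrm{Id}$ at $0$. By degree theory, there are $w_j\to0$ such that $E_j=F_{w_j}(\Omega(u_j))$ satisfies $\Pi(E_j)=0$. Moreover, $\Per(E_j)<|\Gamma|$, and $\delta_j=\Vol(E_j\sd\Omega_\Gamma)$ tends to $0$.

Since $\Gamma$ is non-degenerate, there are $\Lambda,c'>0$ such that, for all $f\in W^{1,2}(\Gamma)$,
\[
\tfrac12Q(f)+\Lambda\sum_i\Big(\int_\Gamma f\phi_i\Big)^2\geq c'\|f\|_{W^{1,2}}^2.
\]
Let $E_j'$ minimise
\[
J_j(E)=\Per(E)+\Lambda|\Pi(E)|^2+2C_0\big(\Vol(E\sd\Omega_\Gamma)-\delta_j\big)_+.
\]
Then $J_j(E_j')\leq J_j(E_j)<|\Gamma|$. Together with \eqref{calibration}, this gives $\Vol(E_j'\sd\Omega_\Gamma)\leq2\delta_j$.

We also have $\Per(E_j')\leq\Per(E)+C\Vol(E\sd E_j')$ for all $E$, with $C$ independent of $j$. By the $\varepsilon$-regularity theorem for such almost minimisers, which holds up to $\partial M$ \cite{DM}, the boundary of $E_j'$ is eventually the graph of a function $f_j$ over $\Gamma$ in the coordinates given by the flow of $Y$, and $f_j\to0$ in $C^1$. Taylor expansion now gives
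\[
J_j(E_j')\geq|\Gamma|+\tfrac12Q(f_j)+\Lambda\sum_i\Big(\int_\Gamma f_j\phi_i\Big)^2-o\big(\|f_j\|_{W^{1,2}}^2\big)\geq|\Gamma|
\]
for large $j$, which is a contradiction.
\end{proof}

\section{Free boundary minimal surfaces of prescribed type}

\subsection{The width}
For $\Phi\in\cA$, let $N(\Phi)$ be the closure of the set of $x\in Z$ for which $\Phi(x)$ is intact. It is non-empty by Theorem \ref{topological}. Composing with pinchings can only shrink it, and composing with diffeomorphisms leaves it unchanged. We define
\[
W(g)=\inf_{\Phi\in\cA}\ \max_{x\in N(\Phi)}|\Phi(x)|_g.
\]
This depends continuously on $g$.

\begin{proposition}\label{width}
If $g$ is convex, then $W(g)$ is the area of an element of $\cM(g)$.
\end{proposition}

\begin{proof}
If $W=W(g)$ were zero, Proposition \ref{small}(1) and Lemma \ref{collapse}, with $A=N(\Phi)$, would give a family in $\cA$ with no intact member. Hence $W>0$.

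Given $\delta>0$, choose $\Phi\in\cA$ with $|\Phi|<W+\delta$ on $N(\Phi)$. Identify $Z$ with a finely subdivided cube, and choose a subcomplex $X\supseteq N(\Phi)$ on which this inequality still holds. A family of diffeomorphisms over $X$ which is homotopic to the identity extends to $Z$. The number $\mathbf L$ of Theorem \ref{minmax} for $\Phi|_X$ therefore satisfies $W\leq\mathbf L<W+\delta$. Thus $W$ is a limit of areas of elements of $\cM(g)$, and Theorem \ref{FL} completes the proof.
\end{proof}

\subsection{Tightening}
Let $g$ be good, let $W=W(g)$, and let $\Gamma$ be the unique element of $\cM(g)$ of area $W$.

\begin{proposition}\label{tight}
For every $r>0$ there is $\Phi\in\cA$ such that, for all $x\in N(\Phi)$:
\begin{enumerate}
\item $|\Phi(x)|\leq W+r$; and
\item $|\Phi(x)|<W$ whenever $d(\Phi(x))\geq r$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\varphi\geq0$ be a smooth function which vanishes exactly on $\Gamma$, and put $g_t=(1+t\varphi)g$. The surface $\Gamma$ is free boundary minimal for $g_t$, with area $W$. For small $t>0$, the areas of the other elements of $\cM(g_t)$ stay away from $W$. Continuity of the width and Proposition \ref{width} then give $W(g_t)=W$. Fix such a $t$, and replace $\varphi$ by $t\varphi$. For every $\delta>0$ there is thus $\Phi\in\cA$ with
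\begin{equation}\label{concentration}
|\Phi(x)|+\int\varphi\,dV(\Phi(x))\leq W+\delta\qquad\text{for all }x\in N(\Phi).
\end{equation}

By Proposition \ref{PS}, there is $0<\eta<\min\{r,1\}$ such that $\|\delta V(u)\|>\eta$ whenever
\[
W-\eta\leq|u|\leq W+\eta,\qquad\int\varphi\,dV(u)\leq2\eta,\qquad d(u)\geq r/2.
\]
Take $\Phi$ as in \eqref{concentration}, with $\delta\leq\eta$ to be fixed below. These conditions hold on the compact set
\[
A=\{x\in N(\Phi):|\Phi(x)|\geq W-\eta,\ d(\Phi(x))\geq r/2\}.
\]
A partition of unity gives a continuous function $\chi:Z\to[0,1]$, equal to $1$ on $A$, and a continuous family of smooth fields $X_x$ tangent to $\partial M$, such that
\[
\|X_x\|_{C^1}\leq\chi(x),\qquad\delta V(\Phi(x))(X_x)\leq-\eta\chi(x).
\]

As in \cite[\S3.1]{MNS}, let $\mathrm E$ be the exponential map of a metric for which $\partial M$ is totally geodesic. For small $\tau$, the maps $p\mapsto\mathrm E(\tau X_x(p))$ are diffeomorphisms of $M$. Let $\Phi'$ be their composition with $\Phi$. On $N(\Phi)=N(\Phi')$ we have
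\[
|\Phi'|\leq|\Phi|-\tau\eta\chi+C\tau^2\chi^2,\qquad|d(\Phi')-d(\Phi)|\leq C\tau,
\]
where $C$ is independent of $\Phi$. Choose $\tau$ with $C\tau\leq\eta/2$, and then choose $\delta<\tau\eta/2$.

Now $|\Phi'|\leq|\Phi|$ on $N(\Phi')$, which gives (1). If $d(\Phi'(x))\geq r$, then $d(\Phi(x))\geq r/2$. So either $|\Phi(x)|<W-\eta$, or $x\in A$ and $|\Phi'(x)|\leq W+\delta-\tau\eta/2<W$. This gives (2).
\end{proof}

\subsection{Determining the type and the index}

\begin{theorem}\label{goodcase}
The surface $\Gamma$ has type $(\gamma,b)$ and index at most $\dim Z$.
\end{theorem}

\begin{proof}
Let $k\geq1$ be the index of $\Gamma$, and let $F_w$, $r_0$ and $c$ be as in Proposition \ref{local}. Let $r\leq r_0/4$, and take $\Phi$ as in Proposition \ref{tight}. Write $N=N(\Phi)$, $d(x)=d(\Phi(x))$ and $a_x=a_{\Phi(x)}$.

On $N\cap\{d\leq4r\}$, the function $a_x$ has a unique maximum point $\mu(x)$, which depends continuously on $x$. On $N\cap\{r\leq d\leq4r\}$ we have $a_x(0)<W\leq a_x(\mu(x))$. Hence $\mu\neq0$ there, and we put $\nu=-\mu/|\mu|$. By concavity,
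\begin{equation}\label{descent}
a_x(t\nu(x))\leq a_x(0)<W\quad\text{for }0\leq t\leq1,\qquad a_x(\nu(x))\leq W-2c.
\end{equation}

Suppose that $\Gamma$ does not have type $(\gamma,b)$. Let $C$ be the constant of Lemma \ref{collapse}. The area of $\Gamma$ in a ball of radius $2C\rho$ is $O(\rho^2)$, and $V(u)$ is close to $\Gamma$ when $u$ is $3r$-close to $\Gamma$ and $r$ is small. Choosing first $\rho$ and then $r$ small, we may therefore arrange that
\begin{equation}\label{cost}
|F_w\circ\psi\circ u|\leq|F_w\circ u|+c
\end{equation}
for all such $u$, all $w\in B^k$, and all $\psi$ satisfying Lemma \ref{collapse}(2). By Proposition \ref{small}(2), after reducing $r$ we may apply Lemma \ref{collapse} with $A=N\cap\{d\leq2r\}$ and $U=\{d<3r\}$. Let $\psi_x$ be the resulting family.

Let $t:\R\to[0,1]$ be continuous, equal to $1$ on $[2r,3r]$, and supported in $(r,4r)$. Define $w=t(d)\nu$ on $N$, extend it continuously to a map $Z\to B^k$, and put
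\[
\Phi'(x)=F_{w(x)}\circ\psi_x\circ\Phi(x).
\]
Then $\Phi'\in\cA$ and $N(\Phi')\subseteq N\cap\{d\geq2r\}$. Where $2r\leq d\leq3r$, \eqref{descent} and \eqref{cost} give $|\Phi'|\leq W-c$. Where $d\geq3r$, $\psi_x$ is the identity, and $|\Phi'|\leq|\Phi|<W$. The maximum of $|\Phi'|$ over the compact set $N(\Phi')$ is thus less than $W$, which contradicts the definition of $W$.

Suppose now that $k>\dim Z$. A map from a closed subset of $Z$ to the sphere $\partial B^k$ then extends continuously over $Z$. Extend $\nu$ in this way, and take $t$ equal to $1$ on $[0,3r]$ and to $0$ on $[4r,\infty)$. The family $F_{t(d)\nu}\circ\Phi$ has area at most $W-2c$ on $N\cap\{d\leq3r\}$, and area less than $W$ on the rest of $N$. This again contradicts the definition of $W$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
The types $(0,1)$ and $(0,2)$ are provided by \cite{SSWZ} and by \cite{MNS,AMW} respectively. Let $2\gamma+b\geq3$. By Lemma \ref{good}, $g$ is a smooth limit of good metrics $g_j$. By Theorem \ref{goodcase}, each $(M,g_j)$ contains a properly embedded free boundary minimal surface of type $(\gamma,b)$ and of index at most $\dim Z$. By Theorem \ref{FL}, a subsequence converges smoothly, with multiplicity one, to a properly embedded free boundary minimal surface of type $(\gamma,b)$ in $(M,g)$. The index cannot increase in such a limit. Since $\dim Z$ equals $2b$ when $\gamma=0$, and $2\gamma+2b+1$ when $\gamma\geq1$, the proof is complete.\qed

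\begin{thebibliography}{99}

\bibitem{AFM} E. Acerbi, N. Fusco and M. Morini. \emph{Minimality via second variation for a nonlocal isoperimetric problem.} Comm. Math. Phys. \textbf{322} (2013).

\bibitem{AMW} A. Ach\'e, D. Maximo and H. Wu. \emph{Metrics with nonnegative Ricci curvature on convex three-manifolds.} Geom. Topol. \textbf{20} (2016).

\bibitem{Al} W. K. Allard. \emph{An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled.} Proc. Sympos. Pure Math. \textbf{44} (1986).

\bibitem{ACS} L. Ambrozio, A. Carlotto and B. Sharp. \emph{Compactness analysis for free boundary minimal hypersurfaces.} Calc. Var. Partial Differential Equations \textbf{57} (2018).

\bibitem{Ba} D. Bachman. \emph{Topological index theory for surfaces in 3-manifolds.} Geom. Topol. \textbf{14} (2010).

\bibitem{Br} N. Broaddus. \emph{Homology of the curve complex and the Steinberg module of the mapping class group.} Duke Math. J. \textbf{161} (2012).

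\bibitem{Chu} A. C.-P. Chu. \emph{Minimal surfaces with arbitrary genus in 3-spheres of positive Ricci curvature.} arXiv:2508.06019.

\bibitem{CL} A. C.-P. Chu and Y. Li. \emph{Existence of 5 minimal tori in 3-spheres of positive Ricci curvature.} Preprint (2024).

\bibitem{CLW} A. C.-P. Chu, Y. Li and Z. Wang. \emph{Min-max theory and minimal surfaces with prescribed genus.} arXiv:2507.23239.

\bibitem{DM} G. De Philippis and F. Maggi. \emph{Regularity of free boundaries in anisotropic capillarity problems and the validity of Young's law.} Arch. Ration. Mech. Anal. \textbf{216} (2015).

\bibitem{FS} G. Franz and M. Schulz. \emph{Topological control for min-max free boundary minimal surfaces.} Preprint (2023).

\bibitem{FL} A. Fraser and M. Li. \emph{Compactness of the space of embedded minimal surfaces with free boundary in three-manifolds with nonnegative Ricci curvature and convex boundary.} J. Differential Geom. \textbf{96} (2014).

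\bibitem{GJ} M. Gr\"uter and J. Jost. \emph{On embedded minimal disks in convex bodies.} Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{3} (1986).

\bibitem{GJ2} M. Gr\"uter and J. Jost. \emph{Allard type regularity results for varifolds with free boundaries.} Ann. Scuola Norm. Sup. Pisa \textbf{13} (1986).

\bibitem{HK} R. Haslhofer and D. Ketover. \emph{Free boundary minimal disks in convex balls.} arXiv:2307.01828.

\bibitem{He} F. H\'elein. \emph{Harmonic maps, conservation laws and moving frames.} Cambridge University Press (2002).

\bibitem{JZZ} X. Jiao, Q. Zhao and H. Zhu. \emph{Local variational properties of non-degenerate free boundary minimal hypersurfaces.} arXiv:2605.25585.

\bibitem{KKMS} M. Karpukhin, R. Kusner, P. McGrath and D. Stern. \emph{Embedded minimal surfaces in $\mathbb S^3$ and $\mathbb B^3$ via equivariant eigenvalue optimization.} arXiv:2402.13121.

\bibitem{KS} D. Ko and G. Shao. \emph{Free boundary minimal annuli in convex balls.} arXiv:2608.14679.

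\bibitem{MN1} F. C. Marques and A. Neves. \emph{Min-max theory and the Willmore conjecture.} Ann. of Math. \textbf{179} (2014).

\bibitem{MN2} F. C. Marques and A. Neves. \emph{Morse index of multiplicity one min-max minimal hypersurfaces and topology.} Adv. Math. \textbf{378} (2021).

\bibitem{MNS} D. M\'aximo, I. Nunes and G. Smith. \emph{Free boundary minimal annuli in convex three-manifolds.} J. Differential Geom. \textbf{106} (2017); arXiv:1312.5392.

\bibitem{SSWZ} L. Sarnataro, D. Stryker, Z. Wang and X. Zhou. \emph{Existence of free boundary minimal disks in convex regions.} arXiv:2606.02396.

\bibitem{Si} L. Simon. \emph{Lectures on geometric measure theory.} Australian National University (1983).

\bibitem{WZ} Z. Wang and X. Zhou. \emph{Existence of four minimal spheres in $S^3$ with a bumpy metric.} arXiv:2305.08755.

\bibitem{Wh} B. White. \emph{A strong minimax property of nondegenerate minimal submanifolds.} J. Reine Angew. Math. \textbf{457} (1994).

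\end{thebibliography}

\end{document}
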